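\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\mcA}{\mathcal A}
\newcommand{\mcF}{\mathcal F}
\newcommand{\mcP}{\mathcal P}
\newcommand{\mcR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\ud}{\,\mathrm d}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Aut}{Aut}
\renewcommand{\theenumi}{\roman{enumi}}

\title{Generic Rajchman measures and the spectral isomorphism problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
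\subjclass[2020]{Primary 37A30, 37A35; Secondary 37A25, 43A46, 54E52, 60G15}
\keywords{Spectral isomorphism, spectrally determined system, Gaussian action, mixing, Baire category}

\begin{document}

\begin{abstract}
Two measure-preserving transformations are spectrally isomorphic if their Koopman operators are unitarily equivalent. An old conjecture predicts that the transformations spectrally isomorphic to a given ergodic one form either a single isomorphism class or uncountably many. We disprove it: for every positive integer $r$, there is a mixing transformation for which the number of classes is exactly $r$. In particular, a mixing transformation can be determined by its spectrum. The examples are quotients, by finite groups, of Gaussian transformations built on a generic Rajchman measure, and we describe their spectral isomorphism classes completely.
\end{abstract}

\maketitle

\section{Introduction}

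The \emph{Koopman operator} of an invertible measure-preserving transformation $T$ of a standard probability space $(X,\mu)$ is the unitary operator $U_Tf=f\circ T$ on $L^2(X,\mu)$. Two transformations are \emph{spectrally isomorphic} if their Koopman operators are unitarily equivalent. Isomorphic transformations are spectrally isomorphic, and one can measure how much information the spectrum loses by the number $s(T)$ of isomorphism classes of transformations that are spectrally isomorphic to $T$. When $s(T)=1$, one says that $T$ is \emph{spectrally determined}.

Ergodic transformations with discrete spectrum are spectrally determined \cite{HvN}. At the other extreme, all Bernoulli shifts have the same spectrum, and entropy distinguishes continuum many of them. Weakly mixing examples with $s(T)=1$ come from a theorem of Foia\c{s} and Str\u{a}til\u{a} \cite{FS}: an ergodic stationary process whose spectral measure is atomless and carried by a Kronecker set must be Gaussian. Parreau \cite{Par} extended that theorem to independent Helson sets. The resulting transformations are not mixing, because a Helson set carries no probability measure whose Fourier coefficients tend to $0$.

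This paper concerns the following statement, which Kanigowski and Lema\'nczyk record as an old conjecture in their survey \cite[Section~2.2]{KL}.

\begin{conjecture}
If $T$ is ergodic, then either $s(T)=1$ or $s(T)$ is uncountable.
\end{conjecture}

We show that every finite value occurs.

\begin{theorem}\label{thi:main}
For every integer $r\ge1$, there is a mixing transformation $T$ of an atomless standard probability space with $s(T)=r$.
\end{theorem}

As far as we know, the case $r=1$ is also new.

To describe the examples, let $\mcR$ be the set of \emph{Rajchman measures}, that is, of Borel probability measures $\sigma$ on the circle $\T$ such that $\hat\sigma(m)\to0$ as $|m|\to\infty$. With the metric $\sup_m|\hat\sigma(m)-\hat\sigma'(m)|$, it is a closed subset of $c_0(\Z)$, hence a Polish space. A property is \emph{generic} if it holds on a comeager subset of $\mcR$. Given $\sigma\in\mcR$ and $d\ge1$, multiplication by the variable on $L^2(\sigma)\otimes\C^d$ defines a mixing Gaussian transformation, which commutes with the natural action of $U(d)$. For a closed subgroup $K\le U(d)$, let $T_K$ be its factor on the $\sigma$-algebra of $K$-invariant sets. The \emph{trace distribution} of $K$ is the image of the Haar measure of $K$ under $\tr\colon K\to\C$.

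\begin{theorem}\label{thi:class}
The following holds for the generic $\sigma\in\mcR$, every $d\ge 1$, and every closed subgroup $K\le U(d)$.
\begin{enumerate}
\item A transformation is spectrally isomorphic to $T_K$ if and only if it is isomorphic to $T_{K'}$ for a closed $K'\le U(d)$ with the same trace distribution as $K$.
\item If $K'\le U(d)$ is closed, then $T_K$ and $T_{K'}$ are isomorphic if and only if $K$ and $K'$ are conjugate in $U(d)$.
\end{enumerate}
\end{theorem}

For instance, if $K$ is a group of order $n$ in its regular representation, then $s(T_K)$ is the number of isomorphism types of groups of order $n$. Thus $n=4$ already refutes the conjecture.

Producing spectrally isomorphic quotients is the easy part of the theorem, and is in the spirit of Sunada's construction of isospectral manifolds \cite{Sun}. The difficulty is to show that nothing else has the same spectrum. The Foia\c{s}--Str\u{a}til\u{a} argument does not apply directly, since $T_K$ is in general not generated by functions of spectral type $\sigma$ and may have no such functions at all. We use the next result instead. In its statement, $\check\sigma$ is the image of $\sigma$ under complex conjugation.

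\begin{theorem}\label{thi:structure}
For the generic $\sigma\in\mcR$, the measures $\sigma^{*k}*\check\sigma^{*l}$, $k,l\ge0$, are mutually singular and the following holds. Let $S$ be an ergodic transformation whose maximal spectral type is absolutely continuous with respect to their sum. Suppose that there is a constant $c$ such that, for all $k,l$, the spectral multiplicity of $S$ is at most $c^{k+l}$ almost everywhere for $\sigma^{*k}*\check\sigma^{*l}$. Then there are a unitary operator $V$, of spectral type absolutely continuous with respect to $\sigma$, and a compact group $K$ of unitaries commuting with $V$, such that $S$ is isomorphic to the quotient by $K$ of the Gaussian transformation defined by $V$.
\end{theorem}

Our starting point is the approach of Melleray and Tsankov \cite{MT}, who study a generic representation through the closed group that it generates. They show, by Baire category and approximation by finite-dimensional tori, that the powers of a generic unitary operator are dense in a copy of the group $L^0(\T)$ of measurable circle-valued functions. They then carry this group over to a probability space by the Gaussian construction. Now the closed group generated by a transformation is a spectral invariant. So every transformation with the spectrum of their Gaussian example comes with an action of $L^0(\T)$, and such actions are much more rigid than actions of $\Z$.

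A mixing transformation generates a discrete group, so this reasoning has to be modified. In Section~\ref{s:generic}, we prove that for a generic Rajchman measure, the powers still imitate the finite-dimensional tori of $L^0(\T)$ well enough to reproduce the distributions of all polynomials of low degree. In Section~\ref{s:action}, we deduce that a dense subgroup $\Gamma$ of $L^0(\T)$ acts on every system of the relevant spectral type. In Section~\ref{s:structure}, we show that an ergodic action of $\Gamma$ of this type which is not a factor of the expected Gaussian action has factorially growing multiplicities. The counting is done in Section~\ref{s:count}.

Several other ideas are borrowed. The metric on $\mcR$ is the analogue for measures of the metric on mixing transformations studied by Tikhonov \cite{Tik}. Category constructions of thin sets go back to Kaufman \cite{Kau}, and independent sets carrying Rajchman measures to Rudin \cite{Rud}. Solecki \cite{Sol} used products of functions to find constraints on the Koopman representations of $L^0(\T)$. Theorem~\ref{thi:structure} is related to the representation theorems for rotatable arrays of Aldous and Kallenberg \cite{Ald,Kal}, and the comparison of $N!$ with $c^N$ in its proof is familiar from Deligne's work on tensor categories \cite{Del}. Passing to extensions in which invariant $\sigma$-algebras become larger is a technique of Austin and Host \cite{Aus,Hos}. Finally, the description of the factors of Gaussian--Kronecker systems, and of the isomorphisms between them, is due to Thouvenot \cite{Tho} and Lema\'nczyk--Parreau--Thouvenot \cite{LPT}. Part (ii) of Theorem~\ref{thi:class} is obtained by their method. We need these facts for actions of $\Gamma$, and we prove them in that form in Appendix~\ref{a:gauss}.

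\smallskip
\noindent\textbf{Notation.} Probability spaces are standard, and transformations are invertible and measure-preserving. Hilbert spaces are complex and separable; $\bar H$ is the conjugate of $H$ and $H^{\odot k}$ its $k$th symmetric power. Unitary groups carry the strong operator topology. Integrals over compact groups are taken with respect to normalized Haar measure. We write $\iota\colon\T\to\T$ for the identity function. The \emph{degree} of the character $z\mapsto\prod_iz(i)^{m_i}$ of a torus $\T^I$ is $\sum_i|m_i|$, and the degree of a trigonometric polynomial is the largest degree of a character occurring in it. We refer to \cite{Gla} for joinings and Markov operators.

\section{Preliminaries}\label{s:prelim}

In this section, $\sigma$ is any atomless Borel probability measure on $\T$.

\subsection{The group $\Gamma$}
Let $\mcP_n$ be the partition of $\T$ into $2^n$ half-open dyadic arcs, and let $\mcA$ be the countable algebra generated by all these arcs. Let $\Gamma^{(n)}$ be the group of functions $\T\to\T$ that are constant on the cells of $\mcP_n$ and whose values are roots of unity. Put $\Gamma=\bigcup_n\Gamma^{(n)}$. This is a countable abelian group, which we regard as discrete.

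A \emph{configuration} is a finitely supported function $\omega\colon\T\to\{-1,0,1\}$, and $|\omega|$ is the size of its support. The configurations form a standard Borel space $\Sigma=\bigsqcup_{k,l\ge0}\Sigma_{k,l}$, where $\Sigma_{k,l}$ consists of the functions
\[
\delta_{x_1}+\dots+\delta_{x_k}-\delta_{y_1}-\dots-\delta_{y_l}
\]
with all $k+l$ points distinct. Let $\sigma_{k,l}$ be the image of $\sigma^{\otimes(k+l)}$ on $\Sigma_{k,l}$, and let $\sigma_\Sigma=\sum_{k,l}2^{-k-l-2}\sigma_{k,l}$. A Borel function $g\colon\T\to\T$ defines a function on $\Sigma$ by
\[
g(\omega)=\prod_xg(x)^{\omega(x)}.
\]
For two such functions, $\|g-h\|_{L^2(\sigma_{k,l})}\le(k+l)\|g-h\|_{L^2(\sigma)}$, and summing gives
\begin{equation}\label{eq:lip}
\|g-h\|^2_{L^2(\sigma_\Sigma)}\le8\,\|g-h\|^2_{L^2(\sigma)}.
\end{equation}
The image of $\sigma_{k,l}$ under $\omega\mapsto\iota(\omega)$ is $\sigma^{*k}*\check\sigma^{*l}$.

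Distinct configurations $\omega$ give distinct characters $g\mapsto g(\omega)$ of $\Gamma$, so we view $\Sigma$ as a Borel subset of $\hat\Gamma$. We say that a unitary representation of $\Gamma$ is \emph{polynomial} if its maximal spectral type is absolutely continuous with respect to $\sigma_\Sigma$, and \emph{of degree one} if that type is absolutely continuous with respect to $\sigma_{1,0}$. The representations of degree one are the direct sums of subrepresentations of $L^2(\sigma)$, on which $\Gamma$ acts by multiplication. The letter $\Pi$ will denote the projection-valued spectral measure of a representation.

A \emph{$\Gamma$-system} is a probability space with a measure-preserving action of $\Gamma$. It is polynomial if its Koopman representation is. For $A\in\mcA$, put
\[
\Gamma_A=\{g\in\Gamma:g=1\text{ outside }A\}.
\]
In a $\Gamma$-system, let $\mcF_A$ be the $\sigma$-algebra of $\Gamma_{A^c}$-invariant sets and $E_A$ the conditional expectation onto it. Each $\mcF_A$ is $\Gamma$-invariant. In a polynomial system, $E_A$ is the spectral projection of the set of configurations supported in $A$.

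\begin{lemma}\label{l:indep}
In every $\Gamma$-system, $E_AE_B=E_{A\cap B}$. If the system is ergodic and $A_1,\dots,A_q\in\mcA$ are disjoint, then $\mcF_{A_1},\dots,\mcF_{A_q}$ are independent.
\end{lemma}
\begin{proof}
The projections $E_A$ and $E_B$ commute because $\Gamma$ is abelian. The groups $\Gamma_{A^c}$ and $\Gamma_{B^c}$ generate $\Gamma_{(A\cap B)^c}$, which gives the first claim. In an ergodic system $\mcF_\emptyset$ is trivial, so $\mcF_{A_1}$ is independent of $\mcF_{A_2\cup\dots\cup A_q}$. The second claim follows by induction.
\end{proof}

\subsection{Gaussian systems}
We use the following standard facts; see \cite[Chapters~1--4]{Jan}. For every Hilbert space $H$, there are a probability space $X_H$ and a linear isometric embedding $H\subseteq L^2(X_H)$ such that $H$ generates the $\sigma$-algebra and
\begin{equation}\label{eq:gauss}
\int e^{i\re f}=e^{-\|f\|^2/4}\quad\text{for all }f\in H.
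\end{equation}
These properties determine $X_H$ up to isomorphism, and
\begin{equation}\label{eq:fock}
L^2(X_H)=\bigoplus_{k,l\ge0}H^{\odot k}\otimes\bar H^{\odot l}.
\end{equation}
A contraction $C\colon H\to H'$ induces the Markov operator $\widetilde C=\bigoplus C^{\odot k}\otimes\bar C^{\odot l}$, and the map $C\mapsto\widetilde C$ respects products and adjoints. If $C$ is an isometry, then $\widetilde C$ comes from a factor map $X_{H'}\to X_H$, which is an isomorphism when $C$ is unitary. If $C$ is the orthogonal projection onto $H_0\subseteq H$, then $\widetilde C$ is the conditional expectation onto the factor $X_{H_0}$.

Suppose now that $H$ carries a representation of $\Gamma$ of degree one. Then $X_H$ is a $\Gamma$-system. The spectral type of the summand $(k,l)$ in \eqref{eq:fock} is absolutely continuous with respect to $\sigma_{k,l}$, so $X_H$ is polynomial and ergodic. Multiplication by $\iota$ on $H$ induces a transformation of $X_H$, whose Koopman operator is
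\begin{equation}\label{eq:koop}
\int_\Sigma\iota(\omega)\ud\Pi(\omega).
\end{equation}
If $\sigma\in\mcR$, this transformation is mixing, because $\sigma^{*k}*\check\sigma^{*l}\in\mcR$ for $(k,l)\ne(0,0)$.

For a compact group $K$ of unitaries of $H$ commuting with $\Gamma$, we denote by $X_H/K$ the factor formed by the $K$-invariant sets. When $H=L^2(\sigma)\otimes\C^d$ and $K\le U(d)$ acts on the second factor, we write $Y_K$ for this $\Gamma$-system and $T_K$ for the transformation induced on it by $\iota$.

\begin{lemma}\label{l:mult}
The spectral multiplicity of $Y_K$ is $\sigma_{k,l}$-almost everywhere equal to
\[
m_{k,l}(K)=\int_K(\tr u)^k\,(\overline{\tr u})^l\ud u\le d^{k+l}.
\]
\end{lemma}
\begin{proof}
Let $V=\C^d$, and order $\T$ by identifying it with $[0,1)$. Restricting symmetric functions to the region $x_1<\dots<x_k$, $y_1<\dots<y_l$ identifies $H^{\odot k}\otimes\bar H^{\odot l}$ with $L^2(\sigma_{k,l})\otimes(V^{\otimes k}\otimes\bar V^{\otimes l})$. Here $\Gamma$ acts on the first factor and $K$ on the second. The space of $K$-fixed vectors in the second factor has dimension $m_{k,l}(K)$.
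\end{proof}

\section{The generic Rajchman measure}\label{s:generic}

The only property of a generic measure that we need is the following.

\begin{defn}\label{d:kron}
An atomless probability measure $\sigma$ on $\T$ is \emph{Kronecker in law} if for every $n\ge1$ there are a finite set $I$, a Borel map $\kappa\colon\T\to I$ each of whose fibers lies in one cell of $\mcP_n$, integers $t_1,\dots,t_M$, and points $z_1,\dots,z_M\in\T^I$ such that
\begin{equation}\label{eq:K1}
\frac1M\sum_{j=1}^M\|\iota^{t_j}-z_j\circ\kappa\|^2_{L^2(\sigma)}<\frac1n
\end{equation}
and, for every real trigonometric polynomial $p$ on $\T^I$ of degree at most $n$ with $\|p\|_2\le n$,
\begin{equation}\label{eq:K2}
\Big|\frac1M\sum_{j=1}^Me^{ip(z_j)}-\int_{\T^I}e^{ip(z)}\ud z\Big|\le\frac1n.
\end{equation}
\end{defn}

If the powers of $\iota$ are dense in $L^0(\T,\sigma,\T)$, as for the spectral measure of a generic unitary operator \cite[Section~4]{MT}, one can take $I=\mcP_n$ and any sufficiently well distributed $z_j$. For Rajchman measures, we will take $I$ very large. Polynomially many random points of $\T^I$ then suffice for \eqref{eq:K2}, and they are too few to create a large Fourier coefficient.

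\begin{lemma}\label{l:random}
Let $n,L,b\ge1$ be integers and let $\delta>0$. For $N$ large enough, $M=N^{n+1}$ and $I=\mcP_n\times\{1,\dots,N\}$, there are $z_1,\dots,z_M\in\T^I$ that satisfy \eqref{eq:K2} for all $p$ as in Definition~\ref{d:kron}, and such that
\begin{equation}\label{eq:bias}
\Big|\frac1N\sum_{i=1}^N\prod_{j=1}^Mz_j(P,i)^{m_j}\Big|\le\delta
\end{equation}
whenever $P\in\mcP_n$ and $(m_j)\in\{-L,\dots,L\}^M$ has between $1$ and $b$ non-zero entries.
\end{lemma}
\begin{proof}
Choose all the coordinates $z_j(P,i)$ independently and uniformly in $\T$. By Hoeffding's inequality \cite{Hoe}, the mean of $q$ independent complex random variables of modulus at most $1$ differs from its expectation by more than $\eta$ with probability at most $4e^{-q\eta^2/4}$. The $N$ terms in \eqref{eq:bias} are independent and have expectation $0$. Hence the probability that some instance of \eqref{eq:bias} fails is at most $2^n(2LM+1)^b\cdot4e^{-N\delta^2/4}$, which tends to $0$ as $N\to\infty$.

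The real trigonometric polynomials of degree at most $n$ on $\T^I$ form a space of dimension $R\le(2|I|+1)^n$, on which $\|p\|_\infty\le\sqrt R\,\|p\|_2$. So the ball $\{\|p\|_2\le n\}$ has a $\frac1{4n}$-net for the uniform norm with at most
\[
(1+8n^2\sqrt R)^R=\exp\big(O(N^n\log N)\big)
\]
elements. For each of them, the left-hand side of \eqref{eq:K2} exceeds $\frac1{2n}$ with probability at most $4e^{-M/(16n^2)}$. Since $M=N^{n+1}$, with probability tending to $1$ this happens for none of them, and then \eqref{eq:K2} holds on the whole ball.
\end{proof}

\begin{theorem}\label{t:generic}
The generic $\sigma\in\mcR$ is Kronecker in law.
\end{theorem}
\begin{proof}
Rajchman measures are atomless by Wiener's lemma. Fix $n$. Given $N$, integers $t_1,\dots,t_M$, and points $z_1,\dots,z_M\in\T^{\mcP_n\times\{1,\dots,N\}}$ satisfying \eqref{eq:K2}, define
\[
h(x)=\min_{i\le N}\frac1M\sum_{j=1}^M|x^{t_j}-z_j(P,i)|^2\quad\text{for }x\in P\in\mcP_n.
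\]
Let $O_n$ be the set of $\sigma\in\mcR$ such that $\int h\ud\sigma<1/n$ for some function $h$ of this form. For such a $\sigma$, condition \eqref{eq:K1} holds with $\kappa(x)=(P,i)$, where $x\in P$ and $i$ is the least index attaining the minimum. Each $h$ is bounded and has finitely many discontinuities, and convergence in $\mcR$ implies weak convergence. So $O_n$ is open. By Baire's theorem, it remains to prove that $O_n$ is dense.

Let $\sigma_0\in\mcR$ and $\delta>0$. As $\sigma_0$ is atomless, there are trigonometric polynomials $q_P\ge1_{\T\setminus P}$, for $P\in\mcP_n$, with $\sum_P\int_Pq_P\ud\sigma_0<\frac1{8n}$. Let $w_P$ be the convolution of $\sigma_0|_P$ with a Fej\'er kernel, the same for all $P$, and put $w=\sum_Pw_P$. If the order of the kernel is large enough, then
\[
\sum_P\int q_Pw_P\ud x<\frac1{8n}\qquad\text{and}\qquad\sup_m|\hat w(m)-\hat\sigma_0(m)|\le\delta.
\]
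The second inequality uses $\hat\sigma_0\in c_0(\Z)$. Let $D$ bound the degrees of all the $w_P$ and $q_Pw_P$.

Next, let $\varphi$ be a Fej\'er kernel with $\int|x-1|^2\varphi(x)\ud x\le\frac1{2n}$, and let $L$ be its degree. There is $\theta<1$ such that $0\le\hat\varphi(m)\le\theta$ for $m\ne0$. Choose $b$ with $\theta^b\le\delta$, and take $N$, $M$ and $z_1,\dots,z_M$ from Lemma~\ref{l:random}. Put $t_j=(2D+1)(2L+3)^{j-1}$. The integers
\begin{equation}\label{eq:freq}
m_0+\sum_{j=1}^Mm_jt_j,\qquad|m_0|\le D,\quad|m_1|,\dots,|m_M|\le L+1,
\end{equation}
are pairwise distinct. Consequently,
\begin{equation}\label{eq:factor}
\int\psi_0(x)\prod_{j=1}^M\psi_j(x^{t_j})\ud x=\prod_{j=0}^M\int\psi_j(x)\ud x
\end{equation}
for trigonometric polynomials with $\deg\psi_0\le D$ and $\deg\psi_j\le L+1$ for $j\ge1$. Define
\[
v(x)=\sum_{P\in\mcP_n}\frac1N\sum_{i=1}^Nw_P(x)\prod_{j=1}^M\varphi\big(x^{t_j}\,\overline{z_j(P,i)}\big).
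\]
This is a non-negative trigonometric polynomial, and its integral is $1$ by \eqref{eq:factor}. So $\sigma=v\ud x$ belongs to $\mcR$.

We check that $\sigma\in O_n$. For every $(P,i)$ and every $x\in\T$,
\[
h(x)\le4q_P(x)+\frac1M\sum_{j=1}^M|x^{t_j}-z_j(P,i)|^2.
\]
Integrate this against the term $(P,i)$ of $v$ and sum. By \eqref{eq:factor}, we get
\[
\int h\ud\sigma\le4\sum_P\int q_Pw_P\ud x+\frac1{2n}\sum_P\int w_P\ud x<\frac1n.
\]

Finally, we compare $v$ and $w$. Every frequency of $v$ has the form \eqref{eq:freq} with $|m_1|,\dots,|m_M|\le L$, and its coefficient is
\[
\prod_{j=1}^M\hat\varphi(m_j)\sum_P\hat w_P(m_0)\,\frac1N\sum_{i=1}^N\prod_{j=1}^Mz_j(P,i)^{-m_j}.
\]
The terms with $m_1=\dots=m_M=0$ add up to $w$. Since $\sum_P|\hat w_P(m_0)|\le1$, every other coefficient has modulus at most $\delta$: use \eqref{eq:bias} if at most $b$ of $m_1,\dots,m_M$ are non-zero, and $\theta^b\le\delta$ otherwise. Hence the distance from $\sigma$ to $\sigma_0$ is at most $2\delta$.
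\end{proof}

\section{From a transformation to an action of $\Gamma$}\label{s:action}

Throughout this section, $\sigma$ is Kronecker in law. For each $n$, we fix data as in Definition~\ref{d:kron}, without showing their dependence on $n$, and put
\[
\Delta_n(\omega)=\frac1M\sum_{j=1}^M\big|\iota(\omega)^{t_j}-(z_j\circ\kappa)(\omega)\big|^2\quad\text{for }\omega\in\Sigma.
\]
Then $0\le\Delta_n\le4$, and $\int\Delta_n\ud\sigma_\Sigma\le8/n$ by \eqref{eq:lip} and \eqref{eq:K1}.

\begin{lemma}\label{l:inj}
The map $\iota\colon\Sigma\to\T$ is injective on a $\sigma_\Sigma$-conull Borel set $\Sigma'$ with $\Sigma'=-\Sigma'$. In particular, the measures $\sigma^{*k}*\check\sigma^{*l}$ are mutually singular.
\end{lemma}
\begin{proof}
Fix a subsequence along which $\Delta_n\to0$ almost everywhere, and let $\Sigma'$ be the set where this convergence holds. It is symmetric because $\Delta_n(-\omega)=\Delta_n(\omega)$. Suppose that $\omega,\omega'\in\Sigma'$ are distinct and $\iota(\omega)=\iota(\omega')$. For large $n$, the partition $\mcP_n$ separates the points in the union of their supports, so
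\[
\chi(z)=(z\circ\kappa)(\omega)\,\overline{(z\circ\kappa)(\omega')}
\]
is a non-trivial character of $\T^I$ of degree at most $n$. We have
\[
\frac1M\sum_j|\chi(z_j)-1|^2\le2\Delta_n(\omega)+2\Delta_n(\omega'),
\]
so $\frac1M\sum_je^{i\im\chi(z_j)}\to1$ along the subsequence. But by \eqref{eq:K2}, the limit is $\int_\T e^{i\im x}\ud x\ne1$.
\end{proof}

Let $S$ be a transformation of $(Y,\nu)$. Let $L_S\subseteq L^2(Y)$ be the space of functions whose spectral measure is absolutely continuous with respect to $\iota_*\sigma_\Sigma$. By Lemma~\ref{l:inj}, there is a unique projection-valued measure $\Pi$ on $\Sigma$, acting on $L_S$ and absolutely continuous with respect to $\sigma_\Sigma$, such that $U_S|_{L_S}=\int\iota(\omega)\ud\Pi(\omega)$. For a Borel function $g\colon\T\to\T$, define a unitary operator on $L_S$ by
\[
V_g=\int_\Sigma g(\omega)\ud\Pi(\omega).
\]
Complex conjugation preserves $L_S$ and commutes with $U_S$, so it exchanges $\Pi(B)$ and $\Pi(-B)$. Since $g(-\omega)=\overline{g(\omega)}$, it commutes with $V_g$.

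\begin{prop}\label{p:law}
For every $g\in\Gamma$, the operator $V_g$ preserves the joint distribution of every finite family of elements of $L_S$.
\end{prop}
\begin{proof}
For real $f\in L_S$, put $\Phi(f)=\int e^{if}\ud\nu$. Distributions are determined by characteristic functions, and $V_g$ is linear and commutes with conjugation. So it is enough to show that $\Phi(V_gf)=\Phi(f)$ for real $f$. The functional $\Phi$ is $1$-Lipschitz for the $L^2$ norm. We may therefore assume that $|\omega|$ is essentially bounded for the spectral measure $\rho=\langle\Pi(\cdot)f,f\rangle$. Take $n$ larger than this bound and such that $g\in\Gamma^{(n)}$.

For $m\in\Z^I$, let $f_m$ be the spectral projection of $f$ onto the set of configurations whose sum over $\kappa^{-1}(i)$ is $m_i$ for each $i\in I$. Then $f_{-m}=\overline{f_m}$, and $f_m=0$ unless $\sum_i|m_i|\le n$. For $z\in\T^I$,
\[
(V_{z\circ\kappa}f)(y)=\sum_mz^mf_m(y)=:p_y(z).
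\]
For almost every $y$, the function $p_y$ is a real trigonometric polynomial of degree at most $n$, and $\int\|p_y\|_2^2\ud\nu(y)=\|f\|^2$. Hence \eqref{eq:K2} applies to $p_y$ outside a set of measure at most $\|f\|^2/n^2$, and
\[
\Big|\frac1M\sum_j\Phi(V_{z_j\circ\kappa}f)-\int_{\T^I}\Phi(V_{z\circ\kappa}f)\ud z\Big|\le\frac1n+\frac{2\|f\|^2}{n^2}.
\]
On the other hand, $\Phi(U_S^{t_j}f)=\Phi(f)$ for all $j$, and
\[
\frac1M\sum_j\|U_S^{t_j}f-V_{z_j\circ\kappa}f\|^2=\int\Delta_n\ud\rho.
\]
It follows that
\[
\Big|\Phi(f)-\int_{\T^I}\Phi(V_{z\circ\kappa}f)\ud z\Big|\le\Big(\int\Delta_n\ud\rho\Big)^{1/2}+\frac1n+\frac{2\|f\|^2}{n^2}.
\]
The right-hand side tends to $0$, because $\rho\ll\sigma_\Sigma$. The same estimate holds for $V_gf$, which is real and has the same spectral measure. Finally, $g=z_0\circ\kappa$ for some $z_0\in\T^I$, so the integral over $\T^I$ is the same for $f$ and for $V_gf$.
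\end{proof}

\begin{cor}\label{c:dict}
Suppose that the maximal spectral type of $S$ is absolutely continuous with respect to $\iota_*\sigma_\Sigma$. Then $(V_g)_{g\in\Gamma}$ is the Koopman representation of a polynomial $\Gamma$-system on $Y$, which is ergodic if $S$ is. If $S'$ is another such transformation, a unitary operator intertwines $U_S$ and $U_{S'}$ if and only if it intertwines the two representations of $\Gamma$. For the transformation induced by $\iota$ on $X_H/K$, this construction gives back the $\Gamma$-system $X_H/K$.
\end{cor}
\begin{proof}
Here $L_S=L^2(Y)$. Proposition~\ref{p:law}, applied to $(f,f',ff')$ with $f,f'$ bounded, shows that $V_g$ restricts to an automorphism of the algebra $L^\infty(Y)$ preserving the integral. So $V_g$ is induced by a transformation. The operator $U_S$ and the representation $(V_g)$ each determine $\Pi$ and are determined by it. For both, the space of fixed vectors is the range of $\Pi(\{0\})$. The last assertion follows from \eqref{eq:koop}.
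\end{proof}

\begin{remark*}
Proposition~\ref{p:law} also shows that the Foia\c{s}--Str\u{a}til\u{a} theorem holds for $\sigma$, and thus for the generic Rajchman measure. Let $S$ be any ergodic transformation, and let $H$ be the space of functions whose spectral measure is absolutely continuous with respect to $\sigma$. The operators $V_g|_H$ define an action of $\Gamma$ on the factor generated by $H$. On this factor, $S$ is a limit of elements of $\Gamma$, so the action is ergodic. By Lemma~\ref{l:FS}, the elements of $H$ are Gaussian.
\end{remark*}

\section{Actions of $\Gamma$ with exponentially bounded multiplicities}\label{s:structure}

In this section, $\sigma$ is again an arbitrary atomless probability measure. Our aim is the following theorem.

\begin{theorem}\label{t:structure}
Let $Y$ be an ergodic polynomial $\Gamma$-system. Suppose that, for some constant $c$, its spectral multiplicity at almost every $\omega\in\Sigma$ is at most $c^{|\omega|}$. Then $Y$ is isomorphic to $X_H/K$, for a representation $H$ of degree one and a compact group $K$ of unitaries of $H$ commuting with $\Gamma$.
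\end{theorem}

We fix such a system $(Y,\nu)$. An \emph{extension} of $Y$ is a $\Gamma$-system $Z$ with a factor map onto $Y$, and we view $L^2(Y)$ as a subspace of $L^2(Z)$. Extensions need not be ergodic or polynomial. For $A\in\mcA$, we call a function on a $\Gamma$-system \emph{$A$-split} if it is measurable with respect to $\mcF_A\vee\mcF_{A^c}$. An $A$-split function remains $A$-split in every extension. The next lemma is the only place where the bound on the multiplicities is used.

\begin{lemma}\label{l:growth}
Let $A\in\mcA$. Let $W$ be the set of $f\in L^2(Y)$ that are orthogonal, in every extension of $Y$, to all bounded $A$-split functions. Then $W=\{0\}$.
\end{lemma}
\begin{proof}
The set $W$ is a closed $\Gamma$-invariant subspace, so it is preserved by all spectral projections. Put $B=A^c$, and write each configuration as $\alpha+\beta$, with $\alpha$ supported in $A$ and $\beta$ in $B$. Suppose that $W\ne\{0\}$. Applying a spectral projection, we find a non-zero $f\in W$ whose spectral measure has the form
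\[
\phi(\alpha,\beta)\ud\lambda(\alpha)\ud\lambda'(\beta).
\]
Here $\lambda$ is the restriction of some $\sigma_{k,l}$ to the configurations supported in $A$, and $\lambda'$ is the restriction of some $\sigma_{k',l'}$ to those supported in $B$, both normalized to have mass $1$. Let $q=k+l+k'+l'$ and choose $N$ with $N!>c^{qN}$.

Let $a>0$ be the $\lambda\otimes\lambda'$-measure of $\{\phi>0\}$. By two applications of Jensen's inequality, the set
\[
\{(\alpha_1,\dots,\alpha_N,\beta_1,\dots,\beta_N):\phi(\alpha_i,\beta_j)>0\text{ for all }i,j\}
\]
has measure at least $a^{N^2}$ for $\Lambda=\lambda^{\otimes N}\otimes\lambda'^{\otimes N}$. At almost every point, the $2N$ configurations have disjoint supports. As $\mcA$ is countable, there are pairwise disjoint sets $A_1,\dots,A_N\subseteq A$ and $B_1,\dots,B_N\subseteq B$ in $\mcA$, and a subset $R$ of the displayed set with $\Lambda(R)>0$, on which each $\alpha_i$ is supported in $A_i$ and each $\beta_j$ in $B_j$.

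Put $f_{ij}=E_{A_i\cup B_j}f\in W$. For a permutation $\tau$ of $\{1,\dots,N\}$, let
\[
F_\tau=\prod_{i=1}^Nf_{i\tau(i)}.
\]
The $\sigma$-algebras $\mcF_{A_i\cup B_{\tau(i)}}$, $i\le N$, are independent by Lemma~\ref{l:indep}. Therefore $F_\tau\in L^2(Y)$ and $\langle gF_\tau,F_\tau\rangle=\prod_i\langle gf_{i\tau(i)},f_{i\tau(i)}\rangle$ for $g\in\Gamma$. So the spectral measure of $F_\tau$ is the convolution of those of its factors. It is thus at least the image of $\prod_i\phi(\alpha_i,\beta_{\tau(i)})\,\Lambda|_R$ under the map sending a tuple to $\sum_i\alpha_i+\sum_j\beta_j$. In particular, the image $\rho$ of $\Lambda|_R$ under this map is absolutely continuous with respect to the spectral measure of every $F_\tau$. The measure $\rho$ is non-zero and is carried by $\{|\omega|=qN\}$.

We claim that the cyclic subspaces generated by the $F_\tau$ are pairwise orthogonal. Granting this, the multiplicity is at least $N!$ at $\rho$-almost every point, which contradicts the choice of $N$.

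Let $\tau\ne\tau'$ and $g\in\Gamma$. Choose $i$ such that $j:=\tau(i)\ne\tau'(i)$. We have
\[
\langle F_\tau,gF_{\tau'}\rangle=\int f_{ij}\prod_{e\ne i}h_e\prod_{e}h'_e\ud\nu,
\]
where $h_e\in L^2(\mcF_{A_e\cup B_{\tau(e)}})$ and $h'_e\in L^2(\mcF_{A_e\cup B_{\tau'(e)}})$. We show that every integral of this form vanishes. By the Cauchy--Schwarz inequality and independence, it is bounded by the product of the $L^2$ norms of the factors. So we may assume that all $h_e$ and $h'_e$ are bounded. The integral is then $\int f_{ij}uv\ud\nu$, where $u=h'_i$ is $\Gamma_{B_j}$-invariant, and the product $v$ of the remaining factors is $\Gamma_{A_i}$-invariant.

Let $D=A_i\cup B_j$. Let $Y^*$ be a second copy of $Y$, on which $\Gamma$ acts through the projection $\Gamma=\Gamma_D\times\Gamma_{D^c}\to\Gamma_D$. We mark functions on $Y^*$ with a star. The two actions agree on $\mcF_D$, so we can form the relatively independent joining $Z$ of $Y$ and $Y^*$ over this common factor. It is an extension of $Y$, and $f_{ij}=f_{ij}^*$ in it. Moreover, $u^*$ is $\Gamma_B$-invariant and $v^*$ is $\Gamma_A$-invariant, so $u^*v^*$ and its conjugate are $A$-split. Since $f_{ij}\in W$,
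\[
\int_Yf_{ij}uv=\int_Zf_{ij}^*u^*v^*=\int_Zf_{ij}u^*v^*=0.\qedhere
\]
\end{proof}

The averaging over infinitely many copies in the next proof comes from \cite{LPT}.

\begin{lemma}\label{l:ext}
There is an ergodic extension $Z$ of $Y$ in which every element of $L^2(Y)$ is $A$-split for every $A\in\mcA$.
\end{lemma}
\begin{proof}
Let $u$ be a bounded $A$-split function on an extension of $Y$, and let $E(u\mid Y)$ be its projection to $L^2(Y)$. Form the relatively independent joining over $Y$ of countably many copies of this extension, and let $u_1,u_2,\dots$ be the copies of $u$. The functions $u_m-E(u\mid Y)$ are pairwise orthogonal, so the averages of the $u_m$ converge to $E(u\mid Y)$. Hence $E(u\mid Y)$ is $A$-split in this joining.

By Lemma~\ref{l:growth}, the functions $E(u\mid Y)$ obtained in this way span a dense subspace of $L^2(Y)$, and countably many of them suffice. Do this for each $A\in\mcA$, and join all the resulting extensions relatively independently over $Y$. We obtain an extension $\pi\colon Z_0\to Y$ with the required property, except that it may not be ergodic.

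For each $A$, we can write $\pi=\Psi_A(\xi_A,\eta_A)$ almost everywhere, where the three maps on the right are Borel, $\xi_A$ is $\Gamma_{A^c}$-invariant, and $\eta_A$ is $\Gamma_A$-invariant. These countably many identities hold almost everywhere for almost every ergodic component of $Z_0$. Almost every component also projects onto $\nu$, because $\nu$ is ergodic. Let $Z$ be a component with both properties.
\end{proof}

In the rest of the section, $\mcF_A$ and $E_A$ refer to this system $Z$.

\begin{lemma}\label{l:many}
For every $n$, every $f\in L^2(Y)$ is measurable with respect to $\bigvee_{P\in\mcP_n}\mcF_P$.
\end{lemma}
\begin{proof}
Enumerate the cells as $P_1,\dots,P_{2^n}$. Put $\mathcal G_q=\mcF_{P_1}\vee\dots\vee\mcF_{P_q}$ and $R_q=\bigcup_{e>q}P_e$. We prove by induction on $q$ that $f$ is $\mathcal G_q\vee\mcF_{R_q}$-measurable. This is trivial for $q=0$, and it is the assertion of the lemma for $q=2^n$.

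Assume it for some $q<2^n$, and let $(b_i)$ be an orthonormal basis of $L^2(\mathcal G_q)$ consisting of bounded functions. By independence, $f=\sum_ib_iE_{R_q}(f\bar b_i)$. Let $P=P_{q+1}$. Both $f$ and $b_i$ are $P$-split, so $f\bar b_i$ is in the closed span of the products $uv$ with $u\in L^\infty(\mcF_P)$ and $v\in L^\infty(\mcF_{P^c})$. For such a product, Lemma~\ref{l:indep} gives
\[
E_{R_q}(uv)=u\,E_{R_q}v=u\,E_{R_{q+1}}v.
\]
Hence $E_{R_q}(f\bar b_i)$ is $\mcF_P\vee\mcF_{R_{q+1}}$-measurable, which completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:structure}]
Let $H\subseteq L^2(Z)$ be the space of functions whose spectral measure is absolutely continuous with respect to $\sigma_{1,0}$. By Lemma~\ref{l:FS}, the factor of $Z$ generated by $H$ is $X_H$. By Proposition~\ref{p:factors}~(i), it is enough to show that this factor contains $Y$.

For $\eps\colon\mcP_n\to\{-1,0,1\}$, let $\Sigma(\eps)$ be the set of configurations that have at most one point in each cell $P\in\mcP_n$ and whose sum over $P$ is $\eps(P)$. Every configuration belongs to such a set for large $n$. Hence the spaces $\Pi(\Sigma(\eps))L^2(Y)$ span a dense subspace of $L^2(Y)$. Let $f$ belong to one of them.

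By Lemmas~\ref{l:many} and~\ref{l:indep}, we have $f\in\bigotimes_{P\in\mcP_n}L^2(\mcF_P)$. The group $\Gamma$ is the direct product of the $\Gamma_P$, and $\Gamma_P$ acts only on the factor indexed by $P$. Let $\rho_P$ be the spectral measure of $f$ for $\Gamma_P$. Let $L_P\subseteq L^2(\mcF_P)$ be the space of vectors whose spectral measure for $\Gamma_P$ is absolutely continuous with respect to $\rho_P$. The corresponding subspace of the whole tensor product is $L_P\otimes\bigotimes_{Q\ne P}L^2(\mcF_Q)$, and it contains $f$. As this holds for every $P$, we get $f\in\bigotimes_PL_P$.

If $\eps(P)=\pm1$, then $\rho_P$ is absolutely continuous with respect to the image of $\sigma|_P$ under $x\mapsto\pm\delta_x$. If $\eps(P)=0$, it is carried by the trivial character. The vectors of $L_P$ are moreover fixed by $\Gamma_{P^c}$. Therefore $L_P$ is contained in $H$, in the space of complex conjugates of elements of $H$, or in the constants, according as $\eps(P)$ is $1$, $-1$ or $0$. So $f$ is measurable with respect to the factor generated by $H$.
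\end{proof}

Theorem~\ref{thi:structure} follows from Theorem~\ref{t:generic}, Lemma~\ref{l:inj}, Corollary~\ref{c:dict} and Theorem~\ref{t:structure}, with $V$ the operator of multiplication by $\iota$ on $H$.

\section{Counting isomorphism classes}\label{s:count}

\subsection{The spectral class of $T_K$}
By Theorem~\ref{t:generic}, it suffices to prove Theorem~\ref{thi:class} for a measure $\sigma$ that is Kronecker in law. Corollary~\ref{c:dict} then allows us to replace transformations by $\Gamma$-systems, both for isomorphism and for spectral isomorphism.

\begin{proof}[Proof of Theorem~\ref{thi:class}]
(i) Let $K\le U(d)$ and $K'\le U(d')$ be closed. By Lemma~\ref{l:mult}, $T_K$ and $T_{K'}$ are spectrally isomorphic exactly when $m_{k,l}(K)=m_{k,l}(K')$ for all $k,l$. By the Stone--Weierstrass theorem, this means that $K$ and $K'$ have the same trace distribution. In that case $d=d'$, since $d$ is the largest real number in the support of the distribution.

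Now let $S$ be any transformation spectrally isomorphic to $T_K$. The associated $\Gamma$-system is ergodic, and its multiplicity on $\Sigma_{k,l}$ is $m_{k,l}(K)\le d^{k+l}$. By Theorem~\ref{t:structure}, it is isomorphic to some $X_H/K'$. Decompose $H$ under the compact group $K'$:
\[
H=\bigoplus_\pi H_\pi\otimes V_\pi.
\]
Here the $V_\pi$ are countably many inequivalent irreducible representations of $K'$, and each $H_\pi$ is a representation of $\Gamma$ of degree one. Let $n_\pi\colon\T\to\{0,1,\dots,\infty\}$ be the multiplicity function of $H_\pi$. By Schur's lemma, the space of $K'$-fixed vectors in $H\otimes\bar H$ is $\bigoplus_\pi H_\pi\otimes\bar H_\pi$. Comparing multiplicities on $\Sigma_{1,1}$ gives
\[
\sum_\pi n_\pi(x)n_\pi(y)=m_{1,1}(K)\quad\text{for }\sigma\otimes\sigma\text{-almost every }(x,y).
\]
In particular, each $n_\pi$ is essentially bounded. Let $u$ be a bounded real function with $\int u\ud\sigma=0$. Integrating against $u(x)u(y)$ yields $\sum_\pi(\int n_\pi u\ud\sigma)^2=0$. So every $n_\pi$ is constant almost everywhere, and only finitely many of these constants are non-zero.

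It follows that $H\cong L^2(\sigma)\otimes\C^{d'}$ for a finite $d'$, with $K'$ acting on the second factor. Thus $K'$ is a closed subgroup of $U(d')$ and $S\cong T_{K'}$. By the first paragraph, $d'=d$ and the trace distributions agree.

(ii) Conjugate subgroups clearly give isomorphic transformations. Conversely, suppose that $Y_K\cong Y_{K'}$. By Proposition~\ref{p:factors}~(ii), there is a unitary operator $C$ on $L^2(\sigma)\otimes\C^d$ that commutes with $\Gamma$ and satisfies $CKC^*=K'$. Since $\Gamma$ generates the von Neumann algebra $L^\infty(\sigma)$, the operator $C$ is multiplication by a measurable function $x\mapsto C(x)\in U(d)$. For almost every $x$, the matrix $C(x)uC(x)^*$ equals $CuC^*\in K'$ for all $u$ in a fixed countable dense subset of $K$. By continuity, $C(x)KC(x)^*=K'$ for such an $x$.
\end{proof}

\subsection{Finite groups with a given trace distribution}
Theorem~\ref{thi:main} is now reduced to a statement about characters.

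\begin{prop}\label{p:count}
For every $r\ge1$, there are $d$ and a probability measure on $\C$ that is the trace distribution of exactly $r$ conjugacy classes of closed subgroups of $U(d)$.
\end{prop}
\begin{proof}
Let $p$ be a prime congruent to $1$ modulo $r$. Put $n=pr$ and $d=n+1$, and let $Q\le\T$ be the group of $r$th roots of unity. Consider pairs $(K,\psi)$, where $K$ is a group of order $n$ and $\psi\colon K\to Q$ is a surjective homomorphism. Embed $K$ in $U(d)$ by the direct sum of its regular representation and $\psi$. The trace is $d$ at the identity and $\psi(u)$ at every other element $u$. So all pairs give the same trace distribution.

Conversely, let $K\le U(d)$ be a closed subgroup with this trace distribution. The identity is the only element of trace $d$, so it has Haar measure $1/n$, and $|K|=n$. Subtract the character of the regular representation from the trace. The difference $\psi$ is an integer combination of irreducible characters, its set of values is $Q$, and $\psi(1)=1$. Since $\langle\psi,\psi\rangle=1$, it is an irreducible character of degree one. Hence $K$ comes from a pair $(K,\psi)$.

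Two of these subgroups are conjugate if and only if there is a trace-preserving isomorphism between them, that is, if and only if the pairs are isomorphic. It remains to count pairs. The kernel of $\psi$ is cyclic of order $p$. If $\psi(u)$ generates $Q$, then $u^p$ has order $r$ and the same image as $u$, so the extension splits. The pair is therefore classified by the conjugation action, which is an arbitrary homomorphism
\[
Q\to\Aut(\ker\psi)=(\Z/p\Z)^\times.
\]
As $r$ divides $p-1$, there are exactly $r$ such homomorphisms.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thi:main}]
Take $\sigma\in\mcR$ as in Theorem~\ref{thi:class}, and $K$ with the trace distribution given by Proposition~\ref{p:count}. Then $T_K$ is mixing and $s(T_K)=r$. The underlying space is non-trivial because $m_{1,1}(K)\ge1$, and it is atomless because $T_K$ is mixing.
\end{proof}

The multiplicities in our examples are finite but unbounded, and the values of $s(T)$ that we obtain are finite. This leaves two problems open.

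\smallskip\noindent\textbf{Questions:}
\begin{enumerate}
\item Is there an ergodic transformation $T$ with $s(T)=\aleph_0$?
\item Is there an ergodic transformation $T$ with simple spectrum and $1<s(T)<\infty$?
\end{enumerate}

\appendix
\section{Joinings and factors of Gaussian $\Gamma$-systems}\label{a:gauss}

We prove here the versions for $\Gamma$-systems of the Foia\c{s}--Str\u{a}til\u{a} theorem \cite{FS} and of the results of \cite{Tho,LPT} that were used above. The measure $\sigma$ is only assumed to be atomless, and we use nothing from the paper beyond Section~\ref{s:prelim}.

\begin{lemma}\label{l:FS}
Let $Z$ be an ergodic $\Gamma$-system. Let $H\subseteq L^2(Z)$ be the space of functions whose spectral measure is absolutely continuous with respect to $\sigma_{1,0}$. Then $H$ satisfies \eqref{eq:gauss}, and so the factor that it generates is $X_H$.
\end{lemma}
\begin{proof}
Let $f\in H$. For $P\in\mcP_n$, put $f_P=\Pi(\{\delta_x:x\in P\})f$. For $g\in\Gamma^{(n)}$, the function $gf=\sum_Pg(P)f_P$ has the same distribution as $f$. By continuity, so does $\sum_Pz(P)f_P$ for every $z\in\T^{\mcP_n}$. Averaging over $z$ gives
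\begin{equation}\label{eq:bessel}
\int_Ze^{i\re f}=\int_Z\prod_{P\in\mcP_n}J(|f_P|),\qquad J(t)=\int_\T e^{it\re x}\ud x=1-\frac{t^2}4+O(t^4).
\end{equation}
Each $|f_P|^2$ is $\Gamma^{(n)}$-invariant, while for $P\ne Q$, the function $f_P\overline{f_Q}$ transforms by a non-trivial character of $\Gamma^{(n)}$. So $\sum_P|f_P|^2$ is the conditional expectation of $|f|^2$ onto the $\Gamma^{(n)}$-invariant sets. By reverse martingale convergence and ergodicity, it tends to $\|f\|^2$ almost everywhere.

Applying this to each $f_Q$ with $Q\in\mcP_m$, we obtain
\[
\limsup_n\max_{P\in\mcP_n}|f_P|^2\le\max_{Q\in\mcP_m}\|f_Q\|^2\quad\text{almost everywhere}.
\]
The right-hand side tends to $0$ as $m\to\infty$, since $\sigma$ is atomless. Hence the product in \eqref{eq:bessel}, which is bounded by $1$, converges almost everywhere to $e^{-\|f\|^2/4}$.
\end{proof}

For representations $H,H'$ of degree one, let $\mathcal C(H,H')$ be the set of contractions $H\to H'$ that intertwine them. We give it the Borel structure of the strong operator topology.

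\begin{lemma}\label{l:join}
Every Markov operator $L^2(X_H)\to L^2(X_{H'})$ that intertwines the actions of $\Gamma$ equals $\int\widetilde C\ud m(C)$ for a unique Borel probability measure $m$ on $\mathcal C(H,H')$.
\end{lemma}
\begin{proof}
Such operators correspond to joinings of $X_H$ and $X_{H'}$. The map $C\mapsto\widetilde C$ is injective and Borel. By the existence and uniqueness of the ergodic decomposition, it suffices to show that the ergodic joinings correspond exactly to the operators $\widetilde C$.

In an ergodic joining, Lemma~\ref{l:FS} shows that $H$ and $H'$ are contained in a single space satisfying \eqref{eq:gauss}. The Markov operator of the joining is then $\widetilde C$, where $C$ is the restriction to $H$ of the orthogonal projection onto $H'$. Conversely, let $C\in\mathcal C(H,H')$. Embed $H'$ in $H'\oplus H$ as the first summand, and embed $H$ by $f\mapsto(Cf,(1-C^*C)^{1/2}f)$. This realizes $X_H$ and $X_{H'}$ as factors of the ergodic system $X_{H'\oplus H}$, and the resulting joining has Markov operator $\widetilde C$.
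\end{proof}

\begin{prop}\label{p:factors}
Let $H$ and $H'$ be representations of $\Gamma$ of degree one.
\begin{enumerate}
\item Every factor of $X_H$ is of the form $X_{H_0}/K$, where $H_0\subseteq H$ is a closed invariant subspace and $K$ is a compact group of unitaries of $H_0$ commuting with $\Gamma$.
\item If $X_H/K$ and $X_{H'}/K'$ are isomorphic, there is a unitary $C\in\mathcal C(H,H')$ with $CKC^*=K'$.
\end{enumerate}
\end{prop}
\begin{proof}
(i) Write the conditional expectation onto the factor as $E=\int\widetilde C\ud m(C)$. We have $E^2=E=E^*$. By the uniqueness in Lemma~\ref{l:join}, if $C_1,C_2$ are independent with law $m$, then $C_1C_2$ and $C_1^*$ also have law $m$. Let
\[
H_0=\ker\Big(1-\int C^*C\ud m(C)\Big)=\{f\in H:\|Cf\|=\|f\|\text{ for almost every }C\}.
\]
This is a closed invariant subspace. By separability, almost every $C$ is isometric on it.

For $f\in H$, the random variables $\|C_1C_2f\|\le\|C_2f\|$ have the same law, so they are almost surely equal. Hence almost every $C$ maps $H$ into $H_0$. Both properties also hold for $C^*$. Therefore almost every $C$ is unitary on $H_0$ and vanishes on $H_0^\perp$.

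We may thus regard $m$ as a probability measure on the Polish group of unitaries of $H_0$ commuting with $\Gamma$, and $m*m=m$. An idempotent Borel probability measure on a Polish group is the Haar measure of a compact subgroup \cite[Chapter~III, Theorem~3.1]{Part}. If $K$ is this subgroup, then $E$ is the conditional expectation onto $X_{H_0}/K$.

(ii) Compose the conditional expectation onto $X_H/K$, the isomorphism, and the inclusion into $L^2(X_{H'})$. This gives a Markov operator $\Theta=\int\widetilde C\ud m(C)$ with
\[
\Theta^*\Theta=\int_K\widetilde u\ud u\qquad\text{and}\qquad\Theta\Theta^*=\int_{K'}\widetilde u\ud u.
\]
By uniqueness again, if $C_1,C_2$ are independent with law $m$, then $C_1^*C_2$ is Haar distributed on $K$ and $C_1C_2^*$ is Haar distributed on $K'$. In particular, almost every $C$ is unitary. By Fubini's theorem, there is a unitary $C\in\mathcal C(H,H')$ such that $m$ is carried both by $CK$ and by $K'C$. Then almost surely $C_1C_2^*\in CKC^*$ and $C_1^*C_2\in C^*K'C$. As Haar measures have full support, $K'\subseteq CKC^*$ and $K\subseteq C^*K'C$.
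\end{proof}

\end{document}
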